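\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=22cm,hmarginratio=1:1]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Le}{\mathcal{L}}
\newcommand{\Pol}{\mathcal{P}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Density theorems in several variables]{Density theorems for sampling and interpolation on subsets of lattices and quasicrystals in several complex variables}
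\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for almost every lattice in $\C^n$, Beurling densities characterize which of its subsets are sampling and which are interpolating, simultaneously for all Fock spaces whose weight has a bounded and uniformly positive Levi form. No regularity of the subsets is assumed. The same holds for almost every linear image of a Meyer set, and for explicit quasicrystals without any genericity.

The results follow from a rigidity theorem: on a Meyer set that does not concentrate along a complex subspace, every failure of the density conditions comes from a periodic zero set. The proof combines a maximum principle of Alexandrov type with ergodic theory.
\end{abstract}

\maketitle

\section{Introduction and results}

By a \emph{weight} we mean a continuous function $\phi:\C^n\to\R$ whose Levi form $\Le\phi=(\partial_j\bar\partial_k\phi)$ satisfies
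\begin{equation}\label{weight}
mI\le \Le\phi\le MI
\end{equation}
in the sense of distributions, for some $m,M>0$. For $1\le p\le\infty$, the Fock space $A^p_\phi$ consists of the entire functions $f$ with $fe^{-\phi}\in L^p(\C^n)$. A separated set $\Lambda$ is \emph{sampling} for $A^p_\phi$ if the map $f\mapsto (fe^{-\phi})|_\Lambda$ from $A^p_\phi$ to $\ell^p(\Lambda)$ is bounded below, and \emph{interpolating} if this map is onto. With $K_\phi$ the reproducing kernel of $A^2_\phi$, the lower density of $\Lambda$ is
\[
D^-_\phi(\Lambda)=\liminf_{r\to\infty}\ \inf_{z\in\C^n}\frac{\#(\Lambda\cap B_r(z))}{\int_{B_r(z)}K_\phi(w,w)e^{-2\phi(w)}\,dw}.
\]
The upper density $D^+_\phi(\Lambda)$ is defined with $\limsup$ and $\sup$. For $h_0(z)=\frac\pi2|z|^2$ these are the usual Beurling densities.

In one variable, the following equivalences hold for all separated sets:
\begin{align}
\Lambda\text{ is sampling for }A^p_\phi&\iff D^-_\phi(\Lambda)>1,\label{S}\\
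\Lambda\text{ is interpolating for }A^p_\phi&\iff D^+_\phi(\Lambda)<1.\label{I}
\end{align}
They are due to Lyubarskii, Seip and Wallst\'en for $h_0$ \cite{Ly,Se,SW}, and to Berndtsson, Ortega-Cerd\`a and Seip for general weights \cite{BO,OS}. Building on the work of Lindholm \cite{Li}, Gr\"ochenig, Haimi, Ortega-Cerd\`a and Romero proved the implications ``$\Rightarrow$'' in every dimension \cite[Theorem 1.2]{GHOR}.

The converse implications are false for $n\ge2$, as products of planar lattices show. There are also less obvious exceptional lattices; see \cite{GL,PR} and, for topological obstructions, \cite{DLT}. Sufficient conditions have been found for special lattices \cite{Gr,GL,PR}. The closest general result known to us is that of Luef and Wang \cite{LW}, made more explicit in \cite{LTW}: almost every lattice of density greater than $n^n/n!$ is sampling for $A^2_{h_0}$. They ask whether density alone decides the matter for almost every lattice \cite[Problem A]{LW}.

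We establish \eqref{S} and \eqref{I} for a much larger class of sets. Say that a separated set $\M\subseteq\C^n$ has the \emph{density property} if \eqref{S} and \eqref{I} hold for \emph{every subset} $\Lambda\subseteq\M$, every weight $\phi$ and every $p\in[1,\infty]$. Recall that $\M$ is a \emph{Meyer set} if it is relatively dense and $\M-\M$ is separated. Lattices and cut-and-project sets are Meyer sets.

\begin{theorem}\label{generic}
Let $\M\subseteq\C^n=\R^{2n}$ be a Meyer set. For almost every $A\in\GL(2n,\R)$, the set $A\M$ has the density property. In particular, almost every lattice has the density property.
\end{theorem}

The case $\Lambda=A\Z^{2n}$, $\phi=h_0$ answers the question of Luef and Wang. The main point, however, is that a single null set serves all subsets and all weights. In the language of time-frequency analysis, a Gaussian Gabor system over a generic lattice remains a frame after \emph{any} erasure that leaves lower density above $1$. This resembles the uncertainty principle for cyclic groups of prime order \cite{Ta}. Note also that every separated set is an arbitrarily small perturbation of a subset of such a lattice.

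For aperiodic Meyer sets, genericity can be replaced by an exact criterion. A set $X$ has \emph{positive density in} a real subspace $W$ if
\[
\liminf_{r\to\infty} r^{-\dim_\R W}\,\#(X\cap W\cap B_r)>0 .
\]
A \emph{flat} of $\M$ is a complex subspace $W\ne\{0\},\C^n$ in which $\M-\M$ has positive density.

\begin{theorem}\label{aperiodic}
Let $\M$ be a Meyer set such that $\M-\M$ meets no lattice in a set of positive density in $\C^n$. Then $\M$ has the density property if and only if it has no flat.
\end{theorem}

\begin{cor}\label{explicit}
Let $\alpha,\beta\in\R^{2n}$. Assume that $1,\beta_1,\dots,\beta_{2n}$ are linearly independent over $\Q$, and that so are $\alpha_1,\dots,\alpha_{2n},1+\alpha\cdot\beta$. Then every invertible real-linear image of
\[
\M=\{k+\operatorname{frac}(\beta\cdot k)\,\alpha:\ k\in\Z^{2n}\}
\]
has the density property.
\end{cor}

For example, one can take $\alpha=\beta=(e,e^2,\dots,e^{2n})$. These sets are simple quasicrystals in the sense of Matei and Meyer, who proved that they are universal sampling sets for Paley--Wiener spaces \cite{MM}, following Olevskii and Ulanovskii \cite{OU}.

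Both theorems are consequences of the following one. A \emph{periodic} set $Q$ is a finite union of cosets of a lattice, and $D(Q)$ is its density. A \emph{Hermitian weight} is a function $h(z)=\frac\pi2\langle Hz,z\rangle$ with $H$ positive definite. We put $\det h:=\det H$, which is the constant value of $K_h(z,z)e^{-2h(z)}$.

\begin{theorem}\label{structure}
Let $\M$ be a Meyer set that has no flat and does not have the density property. Then:
\begin{itemize}
\item[(a)] some lattice meets $\M-\M$ in a set of positive density in $\C^n$;
\item[(b)] there are a periodic set $Q\subseteq\operatorname{span}_\Q(\M-\M)$, a Hermitian weight $h$ with $D(Q)>\det h$, and a nonzero $f\in A^\infty_h$ that vanishes on $Q$.
\end{itemize}
\end{theorem}

The conclusion is akin to the Skolem--Mahler--Lech theorem, and to the theorem of Lev and Olevskii on measures with separated support and spectrum \cite{LO}. Our starting point is the method of weak limits, in the form developed in \cite{OS,GHOR}. We add three ingredients.

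(i) \emph{Linear relations are not sparse.} If there is no flat, the support of a linear relation among reproducing kernels has a definite density next to each large coefficient (Lemma \ref{support}). The proof slides paraboloids, as in the Alexandrov--Bakelman--Pucci estimate and in Savin's work \cite{Sa}.

(ii) \emph{A repeated patch forces a period.} When the density conditions fail, some stationary random set is both a zero set and the carrier of a relation. The product of the relation with a translate of the function is again a relation. If the translation matches two large patches, then (i) makes this product vanish (Theorem \ref{period}). The Meyer property is essential here, and we make no claim about general separated sets.

(iii) \emph{Periodic sets are generically sampling.} We find one good linear image by squeezing the Gaussian, and pass to almost all images by plurisubharmonicity (Theorem \ref{periodic}). A related use of analytic dependence on the Gaussian, for one rational lattice, appears in \cite{LW}.

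Section \ref{sec2} contains background on Fock spaces. Sections \ref{sec3} and \ref{sec4} carry out (i) and (ii). Theorems \ref{structure} and \ref{aperiodic} and Corollary \ref{explicit} are proved in Section \ref{sec5}. Section \ref{sec6} treats periodic sets and completes the proof of Theorem \ref{generic}.

\section{Preliminaries}\label{sec2}

\subsection{Notation}
We write $d=2n$, $x\cdot y=\Re\langle x,y\rangle$ and $B_r=B_r(0)$. Balls are open. An \emph{exponential} is a function $e^{\ell}$ with $\ell$ complex-linear. For Hermitian weights, $h<h'$ means that $h'-h$ is a Hermitian weight.

Throughout, $\Delta=\M-\M$ for a Meyer set $\M$. By \cite{La}, $\Delta\subseteq\M+F$ for a finite set $F$. Hence $\Delta+\Delta$ is a finite union of separated sets. A set $P$ is \emph{admissible} if $P-P\subseteq\Delta$. Closed sets are given the compact topology of local Hausdorff convergence, and limits of admissible sets are admissible.

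A \emph{$\psi$-relation} on a separated set $P$ is a sequence $c$ on $P$ such that $ce^{\psi}$ is bounded and
\[
\sum_{\lambda\in P} c_\lambda g(\lambda)=0\qquad\text{for all }g\in A^1_\psi .
\]
If $\psi$ is Hermitian it suffices to test exponentials, since they span a dense subspace of $A^1_\psi$. For Hermitian $h$, the Weyl translate $f_\gamma$ of $f$ is $f(\cdot+\gamma)$ times a multiple of an exponential, chosen so that $|f_\gamma|e^{-h}=(|f|e^{-h})(\cdot+\gamma)$. Relations can be translated in the same way.

\subsection{Known facts}
Apart from the necessity of the density conditions, we use the following from \cite{GHOR}. Constants depend only on $n$, the bounds in \eqref{weight}, and separation constants.

\begin{itemize}
\item[(F1)] One has $K_\phi(z,z)e^{-2\phi(z)}\asymp1$ and $|K_\phi(z,w)|e^{-\phi(z)-\phi(w)}\le Ce^{-c|z-w|}$ (Section 2.2).
\item[(F2)] For $f$ holomorphic on $B_1(z)$, $|f(z)|^2e^{-2\phi(z)}\le C\int_{B_1(z)}|f|^2e^{-2\phi}$. Hence the upper sampling bound holds on separated sets (Lemma 3.1, Corollary 3.2).
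\item[(F3)] The sampling and interpolating sets of $A^p_\phi$ do not depend on $p$ (Theorem 3.4).
\item[(F4)] Let $\Lambda$ be separated, and call $(\Gamma,\psi)$ a \emph{weak limit} of $(\Lambda,\phi)$ if $\Lambda-x_j\to\Gamma$ and $\Le\phi(\cdot+x_j)\to\Le\psi$ weak$^*$ for some $x_j$. If $\Lambda$ is not sampling, then for some weak limit a nonzero $f\in A^\infty_\psi$ vanishes on $\Gamma$ (Theorem 5.3). If $\Lambda$ is not interpolating, then for some weak limit $\Gamma$ carries a nonzero $\psi$-relation (Lemma 5.4 with $\Lambda_j=\Lambda$, and duality).
\end{itemize}

The next lemma is extracted from the proof of \cite[Proposition 4.1]{GHOR}.

\begin{lemma}\label{compact}
Let $\psi_j$ be weights with common constants.
\begin{itemize}
\item[(a)] If $\Le\psi_j\to\theta$ weak$^*$, then $\theta$ is the Levi form of a weight. For every such weight $\psi$ there are entire functions $G_j$ with $\psi_j-\Re G_j\to\psi$ locally uniformly along a subsequence.
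\item[(b)] If $\psi_j\to\psi$ locally uniformly, then every $g\in A^2_\psi$ is a locally uniform limit of functions $g_j\in A^2_{\psi_j}$ with bounded norms.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By \cite[Lemma 2.4]{GHOR}, the forms $\Le\psi_j$ have locally uniformly bounded potentials. These have bounded Laplacians, so a subsequence converges locally uniformly to a potential of $\theta$. Two potentials of one form differ by the real part of an entire function.

(b) Let $r_j\to\infty$ so slowly that $|\psi_j-\psi|\le1$ on $B_{r_j+1}$. Cut $g$ off between the radii $r_j$ and $r_j+1$, and project orthogonally onto $A^2_{\psi_j}$. By H\"ormander's estimate, the correction tends to $0$ in norm. Now use (F2).
\end{proof}

\subsection{The Bergman measure of an almost Hermitian weight}
The following variant of Lindholm's eigenvalue count \cite{Li} connects $D^\pm_\phi$ with $\det h$.

\begin{lemma}\label{mass}
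Let $h$ be Hermitian and $\Omega_L=\{h<\frac\pi2L^2\}$. Let $\phi_j$ be weights with common constants, let $L_j\to\infty$, and assume that $\sup_{\Omega_{2L_j}}|\phi_j-h|=o(L_j^2)$. Then
\[
\int_{\Omega_{L_j}}K_{\phi_j}(z,z)e^{-2\phi_j(z)}\,dz=(\det h+o(1))\,|\Omega_{L_j}|.
\]
\end{lemma}

\begin{proof}
We may assume that $h=h_0$, and we write $L=L_j$. Let $T$ be the Toeplitz operator on $A^2_{\phi_j}$ with symbol $1_{B_L}$. The integral is $\tr T$, and (F1) gives $\tr(T-T^2)=O(L^{d-1})$. So it suffices to show that the number $N$ of eigenvalues above $1/2$ is $(1+o(1))|B_L|$.

Let $1<t<2$, and let $f$ be a unit vector that vanishes to order at least $\pi t^2L^2$ at $0$. By (F2) and the Schwarz lemma on $B_{tL}$, for $z\in B_L$ and $r=|z|^2/(tL)^2$ we have
\[
\log|f(z)|-\phi_j(z)\le\tfrac\pi2t^2L^2(1-r+\log r)+o(L^2)\le-cL^2 .
\]
Such functions span a subspace of codimension $(t^d+o(1))|B_L|$, so $N\le(t^d+o(1))|B_L|$.

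Next let $t<t'<1$. A polynomial of degree at most $\pi t^2L^2$ and norm $1$ in $A^2_{h_0}$ has mass at most $e^{-cL^2}$ outside $B_{t'L}$. Cut it off between the radii $t'L$ and $L$, and project onto $A^2_{\phi_j}$. In the norm of $\phi_j$, the truncated polynomial has size at least $e^{-o(L^2)}$, and by H\"ormander's estimate the correction has size at most $e^{-cL^2/3}$. We obtain a subspace of dimension $(t^d+o(1))|B_L|$ on which $\langle Tf,f\rangle>\frac12\|f\|^2$ for $f\neq0$. Let $t\to1$ in both estimates.
\end{proof}

\section{Contact sets}\label{sec3}

\subsection{Bounded cells}
Let $v:\C^n\to[-\infty,\infty)$ be upper semicontinuous, bounded above, and not identically $-\infty$. Fix $a>0$. We call $x$ a \emph{contact point for $y$} if $x$ maximizes $v-a|\cdot-y|^2$, that is, if
\begin{equation}\label{contact}
v(x+u)\le v(x)+2a\,u\cdot(x-y)+a|u|^2\qquad(u\in\C^n).
\end{equation}
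Every $y$ has a contact point. For large $r$, the contact points of all $y\in B_r$ lie in $B_{3r}$. Let $E$ be the set of all contact points.

We say that $v$ has \emph{bounded cells} if there are $\delta,R>0$ such that $|y_1-y_2|\le R$ whenever $x_i$ is a contact point for $y_i$ and $|x_1-x_2|\le\delta$. In that case, covering $E\cap B_{3r}$ requires at least $cr^d$ balls of radius $\delta/2$. Hence
\begin{equation}\label{thick}
|(E+B_1)\cap B_{4r}|\ge c'r^d\qquad\text{for large }r.
\end{equation}

\begin{lemma}\label{cellsf}
If $0\ne f\in A^\infty_\psi$, then $v=\log|f|-\psi$ has bounded cells.
\end{lemma}

\begin{proof}
Let $|x_1-x_2|\le1$, and put $l_i(z)=v(x_i)+2a(z-x_i)\cdot(x_i-y_i)$ and $w=\nabla l_2-\nabla l_1$. By \eqref{contact}, $v\le\min(l_1,l_2)+9a$ on $B_2(x_1)$, and $l_2(x_2)\le l_1(x_2)+a$. Since $B_2(x_1)\supseteq B_1(x_2)$, the mean of $v$ over $B_2(x_1)$ is at most $v(x_1)+10a-c|w|$. Since $v+M|z|^2$ is subharmonic, this mean is at least $v(x_1)-4M$. So $w$ is bounded, and therefore so is $y_1-y_2$.
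\end{proof}

For relations the corresponding statement depends on the absence of flats.

\begin{lemma}\label{cellsc}
Assume that $\M$ has no flat. Let $\psi$ satisfy \eqref{weight}, and let $0<2a<m$. Let $c$ be a nonzero $\psi$-relation on an admissible set, and put $v=\log|c|+\psi$ on $\supp c$ and $v=-\infty$ elsewhere. Then $v$ has bounded cells, with constants depending only on $\Delta$, $a$, $m$ and $M$.
\end{lemma}

\begin{proof}
We use only that $\Delta$ is separated and has positive density in no nonzero proper complex subspace. This allows an induction on $n$. Take $\delta$ smaller than the separation constant, so that only the case $x_1=x_2=x$ has to be considered.

{\em Step 1 (Normalization).} By (F1), there is $g\in A^2_{\psi-2a|z|^2}$ such that $|g|e^{-\psi+2a|z|^2}$ equals $1$ at $x$ and is at most $C$ everywhere. Let $y=(y_1+y_2)/2$, and define
\[
b_u=\frac{c_{x+u}\,g(x+u)}{c_x\,g(x)}\,e^{2a\langle u,\,x+y\rangle}.
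\]
The product of $g$ with an exponential lies in $A^1_\psi$, so $b$ annihilates all exponentials. Moreover $b_0=1$ and $\supp b\subseteq\Delta$. Applying \eqref{contact} to both $y_1$ and $y_2$ gives
\[
|b_u|\le C\exp\big(-a|u|^2-a|u\cdot(y_1-y_2)|\big).
\]
If the lemma is false, we get such sequences with $|y_1-y_2|\to\infty$. A pointwise limit is a sequence $b$ with admissible support \emph{contained in a real hyperplane through $0$}, with $b_0=1$ and $|b_u|\le Ce^{-a|u|^2}$. By dominated convergence it annihilates all exponentials.

{\em Step 2 (Reduction to a complex subspace).} Among all sequences with these properties, choose one for which the real span $W$ of the support has the least dimension. Clearly $W\ne\{0\}$.

Suppose that $W$ is not complex. Then some complex-linear form $\ell$ is real on $W$ and not identically zero there. For every exponential $g$ and every $t\in\R$ we have $\sum b_ug(u)e^{it\ell(u)}=0$. By the uniqueness theorem for Fourier transforms of finite measures, the restriction of $b$ to $\{\ell=0\}$ also annihilates all exponentials. This contradicts minimality.

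So $W$ is a complex subspace with $1\le\dim_\C W<n$, which is impossible if $n=1$. If $n>1$, then $b$ is an $a|z|^2$-relation in $W$. By the induction hypothesis and \eqref{thick}, its support has positive density in $W$. Since $\supp b\subseteq\Delta$, the subspace $W$ is a flat, a contradiction.
\end{proof}

\subsection{The support of a relation}
In the next lemma it is essential that $\kappa$ does not depend on $\tau$.

\begin{lemma}\label{support}
Assume that $\M$ has no flat, and let $\eta$ be a Hermitian weight. There is $\kappa>0$, and for each $\tau\in(0,1)$ there is $r_0(\tau)$, with the following property. Let $b$ be an $\eta$-relation on an admissible set with $|b|e^\eta\le1$ and $|b_x|e^{\eta(x)}\ge\tau$. Then every ball of radius $r\ge r_0(\tau)$ that has $x$ on its boundary contains at least $\kappa r^d$ points of $\supp b$.
\end{lemma}

\begin{proof}
We may assume that $x=0$ and that the ball is $B=B_r(re)$ with $|e|=1$. Fix a small $a$, and let $v=\log|b|+\eta$. For $0<\sigma<1$, consider the cylinder
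\[
Y=\{te+y':\ r/4\le t\le r/2,\ y'\cdot e=0,\ |y'|\le\sigma r\}.
\]
By Lemma \ref{cellsc}, the points of $Y$ have at least $c_1\sigma^{d-1}r^d$ contact points altogether, and all of these lie in $\supp b$.

Take $r$ so large that $\sigma^2r\ge1$ and $\log(1/\tau)\le a\sigma^2r^2$. Let $\lambda$ be a contact point for $y=te+y'\in Y$. Comparing $\lambda$ with $0$ gives $|\lambda|^2-2\lambda\cdot y\le\sigma^2r^2$, and hence
\begin{equation}\label{cap}
|\lambda|^2\le2t\,\lambda\cdot e+2\sigma r|\lambda|+\sigma^2r^2 .
\end{equation}
Suppose that $\lambda\notin B$, that is, $2r\lambda\cdot e\le|\lambda|^2$. Then $2t\lambda\cdot e\le|\lambda|^2/2$, and \eqref{cap} yields $|\lambda|\le5\sigma r$. Therefore $\lambda\cdot e\le13\sigma^2r$. On the other hand, \eqref{cap} gives $\lambda\cdot e\ge-4\sigma^2r$. By separation, at most $C_1\sigma^{d+1}r^d$ points of $\supp b$ satisfy these three inequalities. The constants $c_1,C_1$ depend only on $\eta$ and $\Delta$. Choose $\sigma$ with $C_1\sigma^2\le c_1/2$, and put $\kappa=c_1\sigma^{d-1}/2$.
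\end{proof}

\section{Stationary zero sets}\label{sec4}

A random set is \emph{stationary} if its law is translation invariant. If a separated stationary set is ergodic, then it almost surely has an asymptotic density, equal to its mean number of points per unit volume.

\subsection{Counting dimensions}
The first lemma is a stationary form of the trace argument of Ramanathan and Steger \cite{RS}. Let $P$ be a separated ergodic stationary set of density $D$, and let $h$ be Hermitian. Let $T:A^2_h\to\ell^2(P)$ be the map $f\mapsto(fe^{-h})|_P$, and let $N$ be the orthogonal projection onto $(\operatorname{ran}T)^\perp$.

\begin{lemma}\label{count}
If $T$ is almost surely injective, then
\begin{equation}\label{trace}
\det h=D-\E\sum_{\lambda\in P\cap[0,1)^d}\|N\delta_\lambda\|^2 .
\end{equation}
If $D<\det h$, then almost surely a nonzero $f\in A^2_h$ vanishes on $P$. If $D>\det h$, then almost surely $P$ carries a nonzero $h$-relation.
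\end{lemma}

\begin{proof}
Let $U$ be the partial isometry in the polar decomposition of $T$, and let $k_z$ be the normalized reproducing kernels. Put $F(z,\lambda)=\det h\,|\langle Uk_z,\delta_\lambda\rangle|^2$. Then
\[
\sum_\lambda F(z,\lambda)=\det h\,\|Uk_z\|^2,\qquad \int F(z,\lambda)\,dz=\|U^*\delta_\lambda\|^2=1-\|N\delta_\lambda\|^2 .
\]
Because of the Weyl translations, $F$ is unchanged when $P$, $z$ and $\lambda$ are translated together. Split $\R^d$ into unit cubes and use stationarity. This shows that $\det h\;\E\|Uk_0\|^2$ equals the right side of \eqref{trace}.

If $T$ is injective, then $\|Uk_0\|=1$, which gives \eqref{trace} and $D\ge\det h$. If $N=0$ almost surely, then $D\le\det h$. The events $\ker T\ne0$ and $N\ne0$ have probability $0$ or $1$, and a nonzero vector orthogonal to the range of $T$ yields an $h$-relation.
\end{proof}

\subsection{Periodicity}

\begin{theorem}\label{period}
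Assume that $\M$ has no flat. Let $P$ be an ergodic stationary admissible set, and let $h<h'$ be Hermitian weights. Suppose that, almost surely, a nonzero function in $A^\infty_h$ vanishes on $P$, and $P$ carries a nonzero $h'$-relation. Then conclusions {\rm(a)} and {\rm(b)} of Theorem \ref{structure} hold.
\end{theorem}

\begin{proof}
Let $P_0\subseteq P$ be the union of the supports of all $h'$-relations on $P$. Let
\[
\mathcal K=\{f\in A^\infty_h:\ f|_{P_0}=0\},
\]
and let $Z$ be the common zero set of $\mathcal K$. Then $\emptyset\ne P_0\subseteq Z\ne\C^n$.

{\em Step 1 (Small nonzero values are rare).} Define
\begin{align*}
\rho_1(x)&=\sup\{|c_x|e^{h'(x)}:\ c\text{ an $h'$-relation on }P,\ |c|e^{h'}\le1\},\\
\rho_2(x)&=\sup\{|f(x)|e^{-h(x)}:\ f\in\mathcal K,\ |f|e^{-h}\le1\}.
\end{align*}
These functions commute with translations of $P$. By normal families they are upper semicontinuous in $(P,x)$ and $(P_0,x)$ respectively, hence measurable. The sets
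\[
X_\tau=\{x\in P:\ 0<\rho_1(x)<\tau\}\cup\{x\in P+\Delta:\ 0<\rho_2(x)<\tau\}
\]
are stationary and decrease to $\emptyset$ as $\tau\to0$. They lie in $P+\Delta$, which is contained in a translate of $\Delta+\Delta$. By dominated convergence, their densities tend to $0$.

Let $\kappa$ and $r_0$ be given by Lemma \ref{support} for $\eta=h'-h$. Fix $\tau$ so small that, by the ergodic theorem, almost surely every $x\in P$ satisfies
\begin{equation}\label{good}
\#(X_\tau\cap B_r(x))<\tfrac12\kappa\,(r/3)^d
\end{equation}
for all sufficiently large $r$. Choose $r_1\ge r_0(\tau^2/2)$ so that the points $x\in P$ satisfying \eqref{good} for all $r\ge r_1$ have positive density. The patch $(P_0-x)\cap B_{r_1}$ is a subset of the finite set $\Delta\cap B_{r_1}$. Hence, for a typical realization, there is a set $S\subseteq P$ of positive density whose points satisfy \eqref{good} for all $r\ge r_1$ and all have the same patch. We fix this realization.

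{\em Step 2 (Differences of $S$ are periods of $Z$).} Let $x,x'\in S$ and $\gamma=x'-x\in\Delta$. If $c$ is an $h'$-relation on $P$ and $f\in\mathcal K$, then $b=cf_\gamma$ is an $\eta$-relation on $P$, because $f_\gamma A^1_\eta\subseteq A^1_{h'}$. We claim that $b=0$.

Call $\lambda\in P_0$ \emph{strong} if $\rho_1(\lambda)\ge\tau$ and $\rho_2(\lambda+\gamma)\ge\tau$. If $\lambda\in\supp b$ is not strong, then $\lambda\in X_\tau$ or $\lambda+\gamma\in X_\tau$. By \eqref{good} at $x$ and at $x'$, for any $c$ and $f$,
\begin{equation}\label{weak}
\#\{\lambda\in\supp b\cap B_r(x):\ \lambda\text{ not strong}\}<\kappa\,(r/3)^d\qquad(r\ge r_1).
\end{equation}

Suppose that there is a strong point. Let $\lambda$ be one closest to $x$, and put $r=|\lambda-x|$. Then $r\ge r_1$, since otherwise the equality of the patches gives $\lambda+\gamma\in P_0$ and $\rho_2(\lambda+\gamma)=0$. Choose $c$ and $f$ that nearly attain $\rho_1(\lambda)$ and $\rho_2(\lambda+\gamma)$. Then $|b|e^\eta\le1$ and $|b_\lambda|e^{\eta(\lambda)}\ge\tau^2/2$. By Lemma \ref{support}, $B_r(x)$ contains at least $\kappa r^d$ points of $\supp b$. None of them is strong, which contradicts \eqref{weak}.

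So there are no strong points. Now let $c$ and $f$ be arbitrary, and suppose that $b_\lambda\ne0$ for some $\lambda$. For large $r$, a ball of radius $r$ with $\lambda$ on its boundary lies in $B_{3r}(x)$, and by Lemma \ref{support} it contains at least $\kappa r^d$ points of $\supp b$. This contradicts \eqref{weak} at radius $3r$, and proves the claim.

The claim says that $f_\gamma\in\mathcal K$ whenever $f\in\mathcal K$. Hence $Z+\gamma\subseteq Z$. Exchanging $x$ and $x'$ gives $Z+\gamma=Z$.

{\em Step 3 (Proof of {\rm(a)}).} The group $\Pi=\{\gamma:Z+\gamma=Z\}$ is closed and contains $S-S$. Let $W$ be its identity component. By the identity theorem, $Z+iW\subseteq Z$, so $W$ is a complex subspace. It is proper because $Z\ne\C^n$.

The set $S$ lies in one coset of $\Pi$, and $O(r^{d-\dim_\R W})$ cosets of $W$ cover $S\cap B_r$. One of these contains at least $cr^{\dim_\R W}$ points of $S\cap B_r$. Taking differences, we see that $\Delta$ has positive density in $W$. There is no flat, so $W=\{0\}$. Thus $\Pi$ is a lattice, and $\Pi\cap\Delta$ contains a translate of $S$.

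{\em Step 4 (Proof of {\rm(b)}).} Let $V=\operatorname{span}_\Q\Delta$. After a translation, $P\subseteq\Delta$. Let $\Pi_0\subseteq V$ be the lattice generated by $d$ independent vectors of $S-S$. Then $Q_0=P_0+\Pi_0$ lies in $Z\cap V$. If finitely many of the $\Pi_0$-cosets in $Q_0$ have total density greater than $\det h$, we are done.

Otherwise $Q_0$ is periodic and $D(Q_0)\le\det h$. It carries a nonzero $h'$-relation $c$. Then $(\bar c_\lambda e^{h(\lambda)})$ is a nonzero vector in $\ell^2(Q_0)$ that is orthogonal to $(fe^{-h})|_{Q_0}$ for all $f\in A^2_h$. Let $Q\supseteq Q_0$ be periodic, and make it stationary by a random translation. This vector and its $\Pi_0$-translates show that the expectation in \eqref{trace} is at least some $\varepsilon>0$ that does not depend on $Q$.

By adding cosets of a sparse sublattice of $\Pi_0$, we can choose $Q\subseteq V$ with $\det h<D(Q)<\det h+\varepsilon$. Then \eqref{trace} fails, so a nonzero $f\in A^2_h\subseteq A^\infty_h$ vanishes on $Q$.
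\end{proof}

\section{Sampling and interpolation}\label{sec5}

\subsection{Stationary weights}
We pass from general weights to Hermitian ones by the corrector construction of stochastic homogenization; see \cite{JKO}.

\begin{lemma}\label{homog}
Let $\theta$ be an ergodic stationary random Levi form of a weight with fixed constants. Let $h$ be the Hermitian weight whose Levi form is the mean of $\theta$. Almost surely, $\theta=\Le\chi$ for a weight $\chi=h+o(|z|^2)$.
\end{lemma}

\begin{proof}
Convolution with a radial bump function of integral $1$ changes a weight by a bounded function, since the Laplacian is bounded. So we may assume that $\theta$ is smooth, with bounded derivatives.

Put $\vartheta=\theta-\Le h$ and $g=4\tr\vartheta$. Consider the translation group acting on square integrable random variables of mean zero. By ergodicity its spectral measure has no atom at $0$. So the multipliers $\xi_i\xi_j/|\xi|^2$ can be applied to $g$. They give stationary, square integrable fields $F_{ij}$ of mean zero, and $\partial_kF_{ij}$ is symmetric in its three indices. Thus $F$ is almost surely the real Hessian of a function $u$. As $\vartheta$ is a Levi form, its Laplacian equals $\Le g$. Dividing by the symbol of the Laplacian gives $\Le u=\vartheta$.

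By the ergodic theorem, almost surely $F(L\,\cdot)\to0$ weakly in $L^2_{\rm loc}$ as $L\to\infty$. By Rellich's theorem, $L^{-2}u(L\,\cdot)$ minus a suitable affine function tends to $0$ in $L^2(B_3)$. The convergence is uniform on $B_2$, because the Laplacians are bounded. So there are affine functions $l_k$ with $|u-l_k|=o(4^k)$ on $B_{2^{k+1}}$. The difference $l_{k+1}-l_k$ has constant term $o(4^k)$ and gradient $o(2^k)$. Summing these differences gives $u=o(|z|^2)$. Take $\chi=h+u$.
\end{proof}

\subsection{Proof of Theorem \ref{structure}}
The density conditions are necessary by \cite[Theorem 1.2]{GHOR}. So, in view of (F3), there are $\Lambda\subseteq\M$ and a weight $\phi$ in one of two cases:
\begin{itemize}
\item[(S)] $D^-_\phi(\Lambda)>1$ and $\Lambda$ is not sampling;
\item[(I)] $D^+_\phi(\Lambda)<1$ and $\Lambda$ is not interpolating.
\end{itemize}
Fix $0<a<m/3$, with $(1+3a/m)^n<D^-_\phi(\Lambda)$ in case (S), and $(1-3a/m)^n>D^+_\phi(\Lambda)$ in case (I). We verify the hypotheses of Theorem \ref{period}.

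{\em Step 1 (An ergodic limit).} By (F4) there is a weak limit $(\Gamma,\psi)$ together with a nonzero $f\in A^\infty_\psi$ vanishing on $\Gamma$, or a nonzero $\psi$-relation $c$ on $\Gamma$. Let $v=\log|f|-\psi$ or $v=\log|c|+\psi$ accordingly, and let $E$ be its set of contact points. By Lemmas \ref{cellsf} and \ref{cellsc}, \eqref{thick} holds.

The translates of the triple $(\Gamma,\Le\psi,\overline E)$ have a compact metrizable closure, where Levi forms carry the weak$^*$ topology. Average the translates over large balls and take a limit. We get an invariant probability measure on triples $(P,\theta,E')$. By \eqref{thick}, it gives positive mass to the closed set $\{E'\cap\overline{B_1}\ne\emptyset\}$. Choose an ergodic component with the same property. For this component $E'\ne\emptyset$ almost surely. Let $D$ be the density of $P$, and let $h$ and $\chi$ be as in Lemma \ref{homog}. Note that $h\ge m|z|^2$.

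{\em Step 2 (The density of $P$).} A typical $(P,\chi)$ is a weak limit of $(\Lambda,\phi)$. By Lemma \ref{compact}(a), for each $L$ there are $z_L\in\C^n$ and an entire function $G_L$ such that $|\phi(z_L+\cdot)-\Re G_L-\chi|\le1$ on $\Omega_{2L}$ and
\[
\#(\Lambda\cap(z_L+\Omega_L))=\#(P\cap\Omega_L)+O(L^{d-1})=(D+o(1))|\Omega_L| .
\]
Subtracting $\Re G_L$ from a weight does not change $K(z,z)e^{-2\phi(z)}$. By Lemma \ref{mass}, the integral of this function over $z_L+\Omega_L$ is $(\det h+o(1))|\Omega_L|$. Integrating the inequalities that define $D^\pm_\phi$ over centers in $z_L+\Omega_L$, we obtain
\begin{equation}\label{dens}
D^-_\phi(\Lambda)\le D/\det h\le D^+_\phi(\Lambda).
\end{equation}

{\em Step 3 (Passing to the limit at contact points).} Fix a typical triple, and translate it so that $0\in E'$. This preserves the property $\chi=h+o(|z|^2)$. There are $x_j\in E$ and entire functions $G_j$ such that $\Gamma-x_j\to P$ and
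\[
\psi_j:=\psi(x_j+\cdot)-\Re G_j\longrightarrow\chi
\]
locally uniformly. By \eqref{contact}, there are complex-affine functions $\ell_j$ with $v(x_j+u)\le\Re\ell_j(u)+a|u|^2$, with equality at $u=0$.

In case (S), put $f_j=f(x_j+\cdot)e^{-G_j-\ell_j}$. Then $|f_j|\le e^{\psi_j+a|u|^2}$, with equality at $0$. A normal limit of the $f_j$ is a nonzero function in $A^\infty_{h+2a|z|^2}$ that vanishes on $P$. By \eqref{dens}, $D>\det(h+3a|z|^2)$. So Lemma \ref{count} provides, almost surely, a nonzero $(h+3a|z|^2)$-relation on $P$.

In case (I), put $c^j_u=c_{x_j+u}\,e^{G_j(u)-\ell_j(u)}$. Then $|c^j_u|\le e^{-\psi_j(u)+a|u|^2}$, with equality at $0$. Also $\supp c^j\subseteq\Delta$, and $c^j$ annihilates $A^2_{\psi_j-2a|z|^2}$. Let $c^\infty\ne0$ be a pointwise limit along a subsequence. It is supported on $P$. Every exponential $g$ lies in $A^2_{\chi-2a|z|^2}$. Approximate it by functions $g_j$ as in Lemma \ref{compact}(b). By (F2), $|c^j_ug_j(u)|\le Ce^{-a|u|^2}$, so $c^\infty$ annihilates $g$. Hence $c^\infty$ is an $(h-2a|z|^2)$-relation. By \eqref{dens}, $D<\det(h-3a|z|^2)$. So Lemma \ref{count} provides, almost surely, a nonzero function in $A^\infty_{h-3a|z|^2}$ that vanishes on $P$.

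In both cases Theorem \ref{period} applies. \qed

\subsection{Proof of Theorem \ref{aperiodic}}
If there is no flat, apply Theorem \ref{structure}(a). Conversely, let $W$ be a flat. Since $\Delta\subseteq\M+F$, some set $\Lambda=\M\cap(x+W)$ has positive upper Beurling density in $x+W$. Clearly $D^+_\phi(\Lambda)=0$ for every weight $\phi$. If $\Lambda$ were interpolating for $\phi=\varepsilon|z|^2$, then $\Lambda-x$ would be interpolating for the Fock space of $W$ with the weight $\varepsilon|z|^2$. For small $\varepsilon$ this violates the necessary density condition in $W$. \qed

\subsection{Proof of Corollary \ref{explicit}}
On $\R^{d+1}$ define $p_2(k,j)=\beta\cdot k-j$ and $p_1(k,j)=k+p_2(k,j)\alpha$. The kernel of $p_1$ is spanned by $(\alpha,1+\alpha\cdot\beta)$. Hence $p_1$ is injective on every proper rational subspace, and in particular on $\Z^{d+1}$. Also, $p_2$ vanishes on no nonzero rational subspace. We have $\Delta\subseteq p_1(\Z^{d+1}\cap\{|p_2|<1\})$, so $\M$ is a Meyer set.

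Let $X$ be a lattice or a nonzero proper real subspace, and let $Y$ be the real span of $\Z^{d+1}\cap p_1^{-1}(X)$. Then $Y$ is a proper rational subspace, so $\dim Y\le\dim\operatorname{span}X$. If $Y\ne\{0\}$, the restriction $|p_2|<1$ gives $\#(\Delta\cap X\cap B_r)=O(r^{\dim Y-1})$. Thus $\Delta\cap X$ does not have positive density in $\operatorname{span}X$. This property is invariant under invertible linear maps, so Theorem \ref{aperiodic} applies. \qed

\section{Generic images of periodic sets}\label{sec6}

In this section, \emph{sampling} means sampling for $A^2_{h_0}$. By (F3) and (F4), a periodic set is sampling if and only if no nonzero $f\in A^\infty_{h_0}$ vanishes on it.

\begin{theorem}\label{periodic}
Let $Q\subseteq\C^n$ be periodic. For almost every $A\in\GL(2n,\R)$ with $D(AQ)>1$, the set $AQ$ is sampling.
\end{theorem}

\subsection{Symplectic images}
Let $\Sp$ be the group of real-linear maps that preserve $\omega(x,y)=\operatorname{Im}\langle y,x\rangle$.

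\begin{lemma}\label{sympl}
Let $Q$ be separated and sampling. For almost every $\sigma\in\Sp$, there are no $\varepsilon>0$ and nonzero entire $f$ with $|f|\le e^{h_0-\varepsilon|z|^2}$ and $f|_{\sigma Q}=0$.
\end{lemma}

\begin{proof}
{\em Step 1 (Coordinates).} Write $\sigma x=B(x+S\bar x)$, where $S$ lies in the Siegel disc $\{S=S^T,\ \|S\|<1\}$ and $B^*B=(I-S\bar S)^{-1}$. Null sets of matrices $S$ correspond to null sets in $\Sp$. Put
\[
z=x+S\bar x,\qquad w_S(x)=\tfrac\pi2\big(|x|^2+\Re\,\bar x^TS\bar x\big).
\]
Let $\mathcal H_S$ be the space of entire functions $g(z)$ that are square integrable for the probability measure proportional to $e^{-2w_S(x)}dx$.

Takagi's factorization reduces the next two facts to $n=1$ and $S\in[0,1)$, where they are direct computations. First, $h_0(\sigma x)-w_S(x)=\Re q(z)$ for a holomorphic quadratic form $q$. So $f\mapsto f(Bz)e^{-q(z)}$ identifies $A^2_{h_0}$ with $\mathcal H_S$, up to a constant factor in the norm. Second, the functions $E_t(z)=\exp(\pi t^Tz-\frac\pi2t^TSt)$ satisfy $\langle E_t,E_{t'}\rangle=e^{\pi\langle t,t'\rangle}$ in $\mathcal H_S$. They span a dense subspace, by the irreducibility of the Weyl translations.

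Let $e_\alpha$ be the normalized monomials of $A^2_{h_0}$, and expand $E_t(z)=\sum H_\alpha(z)e_\alpha(t)$. The $H_\alpha$ are the holomorphic Hermite polynomials of \cite{EM}. They form an orthonormal basis of $\mathcal H_S$, and $H_\alpha-e_\alpha$ has degree less than $|\alpha|$. If $\rho>1$ and $\rho^2\|S\|<1$, then
\begin{equation}\label{hermite}
\sum_\alpha\rho^{2|\alpha|}|H_\alpha(z)|^2=\int|E_{\rho t}(z)|^2e^{-\pi|t|^2}dt\le Ce^{C|z|^2}.
\end{equation}

{\em Step 2 (A plurisubharmonic function).} Let $\Pol_k$ be the space of polynomials of degree at most $k$. Consider the form
\[
\mathcal Q_S(g)=\sum_{\lambda\in Q}|g(\lambda+S\bar\lambda)|^2e^{-2w_S(\lambda)} ,
\]
and let $u_k(S)$ be the logarithm of its determinant on $\Pol_k\subseteq\mathcal H_S$, divided by $\dim\Pol_k$. The change of basis from $H_\alpha$ to $e_\alpha$ is unipotent, so the determinant can be computed in the fixed basis $e_\alpha$. Since $w_S(\lambda)$ is pluriharmonic in $S$, the Cauchy--Binet formula expresses the determinant as a sum of squared moduli of holomorphic functions of $S$. So $u_k$ is plurisubharmonic.

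By (F2), the forms $\mathcal Q_S$ are bounded on $\mathcal H_S$, locally uniformly in $S$. So the $u_k$ are locally uniformly bounded above. As $Q$ is sampling, $u_k(0)\ge-C$. Hence $(u_k)$ is bounded in $L^1_{\rm loc}$. By Fatou's lemma, $u_k(S)\to-\infty$ only on a null set.

{\em Step 3 (Exceptional matrices).} Suppose that $f$ as in the statement exists for $\sigma$. It remains to show that $u_k(S)\to-\infty$. The corresponding function $g\ne0$ vanishes at all points $\lambda+S\bar\lambda$, and $|g|e^{-w_S}\le e^{-2\varepsilon'|z|^2}$ for some $\varepsilon'>0$.

Let $l=\lfloor\delta k\rfloor$, and let $p\in\Pol_l$ satisfy $\sup_{B_{\sqrt l}}|p|=1$. Then $|p(z)|\le\max(1,|z|/\sqrt l)^l$, and so
\begin{equation}\label{tail}
|gp|e^{-w_S}\le e^{Cl-\varepsilon'|z|^2}.
\end{equation}
On the sphere of radius $\sqrt l$, the mean of $\log|p|$ is at least $-Cl$, by the standard comparison of Mahler measure and supremum norm. The mean of $\log|g|$ there is at least $-C$, by subharmonicity. So $|gp|\ge e^{-Cl}$ somewhere on the sphere, and (F2) gives $\|gp\|\ge e^{-Cl}$. These constants do not depend on $\delta$ or $k$.

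Let $\varphi$ be a unit vector orthogonal to $\Pol_k$. By \eqref{hermite}, $|\varphi(z)|\le C\rho^{-k/2}$ for $|z|^2\le c_1k$. Using \eqref{tail} outside this ball, we get $|\langle gp,\varphi\rangle|\le e^{Cl-c_2k}$. For a small fixed $\delta$ it follows that
\[
\operatorname{dist}(gp,\Pol_k)\le e^{-c_3k}\|gp\|\qquad(p\in\Pol_l,\ k\text{ large}).
\]
Since $\mathcal Q_S(gp)=0$, the form $\mathcal Q_S$ on $\Pol_k$ has at least $\dim\Pol_l\ge c\delta^n\dim\Pol_k$ eigenvalues below $Ce^{-2c_3k}$. The other eigenvalues are bounded, so $u_k(S)\to-\infty$.
\end{proof}

\subsection{From one image to almost all}

\begin{lemma}\label{semigroup}
If a periodic set $Q$ is sampling, then $AQ$ is sampling for almost every $A$ with $0<\det A<1$.
\end{lemma}

\begin{proof}
{\em Step 1.} Let $\mathcal T$ be the set of maps $t=\operatorname{diag}(t_1,\dots,t_n)$ of $\C^n$ with $0<t_1<\dots<t_n<1$. By Lemma \ref{sympl}, for almost every $\sigma$ the set $t\sigma Q$ is sampling for all $t\in\mathcal T$. Apply the lemma again to $r^{-1}t\sigma Q$, with $t_n<r<1$. It follows that $\sigma't\sigma Q$ is sampling for almost every $(\sigma',t,\sigma)\in\Sp\times\mathcal T\times\Sp$.

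The map $(\sigma',t,\sigma)\mapsto\sigma't\sigma$ is a submersion into $\GL(2n,\R)$. Indeed, $A\mapsto A^*\omega$ is a submersion whose fibers are the cosets $\Sp A$. So it suffices to check that $(t,\sigma)\mapsto\sigma^*t^*\omega$ is a submersion at $\sigma=I$. Variations of $t$ give the area forms of the $n$ coordinate planes. A variation $X$ of $\sigma$ changes the value at a pair $u,v$ from the $j$th and $k$th planes by $(t_k^2-t_j^2)\,\omega(Xu,v)$, and $\omega(X\cdot,\cdot)$ is an arbitrary symmetric form. Together these give all $2$-forms.

Thus $O=\Sp\,\mathcal T\,\Sp$ is open. The set of $A$ for which $AQ$ is sampling is Borel, so it contains almost all of $O$. By induction and Fubini's theorem, it contains almost all of the open semigroup $\Sigma=\bigcup_kO^k$.

{\em Step 2.} We show that $\Sigma$ contains every $A$ with $0<\det A<1$. The closure $\overline\Sigma$ in $\GL(2n,\R)$ contains $\Sp$, the scalars in $(0,1]$, and all $\Sp$-conjugates of $\operatorname{diag}(t,1,\dots,1)$ for $0<t<1$. These conjugates are the maps $I+N_{u,v}$ with $0<\omega(u,v)<1$, where
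\[
N_{u,v}x=\omega(x,u)v-\omega(x,v)u .
\]
Passing to the limit, $I+sN_{u,v}\in\overline\Sigma$ for all $s\in\R$ whenever $\omega(u,v)=0$. In that case $N_{u,v}^2=0$.

A $2$-form that vanishes on all such pairs is a multiple of $\omega$. So these $N_{u,v}$ span the space of all traceless maps that are self-adjoint for $\omega$. This space is a complement of $\mathfrak{sp}$ in $\mathfrak{sl}(2n,\R)$. Hence the closed group $\overline\Sigma\cap\overline\Sigma^{\,-1}$ contains $\mathrm{SL}(2n,\R)$, and $\Sigma$ is dense in $\{0<\det<1\}$.

If $0<\det A<1$, then the open set $O^{-1}A$ meets $\{0<\det<1\}$, because $I\in\overline O$. So it meets $\Sigma$, and $A\in O\Sigma\subseteq\Sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{periodic}}
For $n=1$ this is contained in \cite{Ly,SW}. Let $n\ge2$, and assume the theorem in dimension $n-1$. By Lemma \ref{semigroup}, it suffices to find maps $A$, with either sign of the determinant, such that $AQ$ is sampling and $D(AQ)$ is arbitrarily close to $1$.

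{\em Step 1 (Slices).} We may assume that $Q$ is $\Z^d$-periodic, of density $q$, in coordinates $(x,y,w)\in\R\times\R\times\R^{d-2}$. Let $Q'$ be its projection to the variables $(y,w)$. The fiber over $p\in Q'$ consists of $\nu(p)\le q$ distinct cosets $x_i+\Z$. Choose $b\in\R^{d-2}$ so that $\Phi(y,w)=w+yb$ is injective on the countable set $Q'$.

Fix an integer $N>3$. For $s\in\R$ let
\[
Q_s=\{\Phi(p):\ p=(y,w)\in Q',\ |s+y/N|\le\nu(p)/2-1/N\}.
\]
This set is $\Z^{d-2}$-periodic. Each $\Z^{d-1}$-coset of $Q'$ contributes at least $N\nu(p)-2$ cosets to it, so $D(Q_s)\ge q(N-2)$. Up to translation there are only finitely many sets $Q_s$. By induction there is a linear map $B:\R^{d-2}\to\C^{n-1}$, with either sign of the determinant, such that $q(N-3)<|\det B|<q(N-2)$ and all the sets $BQ_s$ are sampling, with uniform constants. For $T>0$ define
\[
A(x,y,w)=\big(T^{-1/2}x+iT^{1/2}y/N,\ B\Phi(y,w)\big).
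\]
Then $1<D(AQ)<N/(N-3)$. We show that $AQ$ is sampling for large $T$.

{\em Step 2 (Squeezing).} The Bargmann transform in the first variable identifies $f\in A^2_{h_0}(\C^n)$ with a function $u\in L^2(\R;A^2_{h_0}(\C^{n-1}))$. Up to a constant factor depending on $T$, the norms agree, and
\[
(|f|e^{-h_0})(A(x,p))=\Big|\int a_p(s)\,e^{-\pi T(s+y/N)^2}e^{2\pi isx}\,ds\Big|,\qquad a_p(s)=(u(s)e^{-h_0})(B\Phi(p)).
\]
By Parseval's formula on each coset $x_i+\Z$, the sum of $|f|^2e^{-2h_0}$ over $AQ$ is a constant multiple of $\int_0^1\sum_{p,i}|d_{p,i}(\xi)|^2d\xi$, where
\[
d_{p,i}(\xi)=\sum_{s\in\xi+\Z}a_p(s)\,e^{-\pi T(s+y/N)^2}e^{2\pi isx_i}.
\]
Let $J$ be the set of the $\nu(p)$ consecutive points $s\in\xi+\Z$ with $-\nu(p)/2\le s+y/N<\nu(p)/2$. The matrix $(e^{2\pi isx_i})_{i,\,s\in J}$ is a Vandermonde matrix up to unimodular factors, and its inverse is bounded uniformly in $p$, $\xi$ and $T$.

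If $s\in\xi+\Z$ and $\Phi(p)\in Q_s$, then $s\in J$, and every $s'\in(\xi+\Z)\setminus J$ satisfies
\[
(s'+y/N)^2-(s+y/N)^2\ge|s'-s|/N .
\]
Solving the Vandermonde system therefore gives
\[
|a_p(s)|\le C_T\max_i|d_{p,i}(\xi)|+C\sum_{j\ne0}e^{-\pi T|j|/N}|a_p(s+j)| ,
\]
with $C$ independent of $T$. Take the $\ell^2$ norm over all such pairs $(s,p)$, and then the $L^2$ norm in $\xi$. Each $p$ occurs for at most $q$ values of $s$. The lower and upper sampling bounds of the sets $BQ_s$ yield
\[
c\|u\|\le C_T'\Big(\int_0^1\sum_{p,i}|d_{p,i}(\xi)|^2d\xi\Big)^{1/2}+C'\sum_{j\ne0}e^{-\pi T|j|/N}\|u\| ,
\]
with $c$ and $C'$ independent of $T$. For large $T$ the last term can be absorbed. \qed

\subsection{Proof of Theorem \ref{generic}}
The space $V=\operatorname{span}_\Q\Delta$ is countable. So it spans only countably many real subspaces and contains only countably many periodic sets. For a real subspace $W\neq\{0\},\C^n$, the maps $A$ for which $AW$ is complex form a proper algebraic set. A flat of $A\M$ is spanned by vectors of $A\Delta$. Hence, for almost every $A$, the set $A\M$ has no flat.

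By Theorem \ref{periodic}, almost every $A$ also has the following property: for every periodic $Q\subseteq V$ and every $B\in\GL(n,\Q(i))$ with $D(BAQ)>1$, the set $BAQ$ is sampling.

Suppose that such an $A\M$ does not have the density property. By Theorem \ref{structure}(b), a nonzero $f\in A^\infty_h$ vanishes on $AQ$, where $Q\subseteq V$ is periodic and $D(AQ)>\det h$. Choose $B\in\GL(n,\Q(i))$ with $h\le h_0\circ B$ and $|\det_\C B|^2<D(AQ)$. Then $D(BAQ)>1$, so $BAQ$ is sampling. But the nonzero function $f\circ B^{-1}\in A^\infty_{h_0}$ vanishes on $BAQ$, a contradiction. \qed

\end{document}
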